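\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator{\PSL}{PSL}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\DD}{\mathcal{D}}

\begin{document}

\title[Double points of Cannon--Thurston maps]
{The dimension of the set of double points of the Cannon--Thurston map
of a Kleinian surface group}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{30F40, 57K32, 28A78, 20F67}

\begin{abstract}
Let $\Gamma$ be a Kleinian surface group, and let $f$ be the
Cannon--Thurston map from the circle onto its limit set.
We show that the double points of $f$ form a set of Hausdorff dimension
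at most $2-\delta$, where $\delta>0$ depends only on the topology of the
surface. It follows that the cut points of a connected limit set of any
finitely generated Kleinian group have dimension less than $2$.
\end{abstract}

\maketitle

\section{Introduction}\label{SA}

Let $\Gamma\cong\pi_1(S)$ be a Kleinian surface group, with limit set
$\Lambda$. By work of Cannon and Thurston \cite{CanT}, extended to the
general case by Mj \cite{Mj1,Mj3}, there is a continuous equivariant map,
$f$, from the circle onto $\Lambda$ (see Section \ref{SB}).
If $\Gamma$ is geometrically infinite, then $\Lambda$ has Hausdorff
dimension $2$ \cite{BiJ}, and $f$ has uncountably many double points.
In the singly degenerate case, these are the cut points of the dendrite
$\Lambda$. In the doubly degenerate case, they make up the fractal arcs
along which a sphere-filling curve touches itself.

Bowditch \cite{Bow1} proved that the cut points have Hausdorff dimension
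less than $2$ when $S$ is closed, $\Gamma$ is singly degenerate, and
$\HH^3/\Gamma$ has positive injectivity radius.
For sphere-filling curves invariant under a cocompact group, Calegari and
Loukidou \cite[Example 6.18]{CalL} bound the dimension of the corresponding
arcs by $2K/(K+1)$, where $K$ is a quasiconformality constant of the curve.
They point out, with numerical examples, that the dimension can stay away
from $2$ while $K$ tends to infinity.
As far as we know, it has remained open whether the dimension is less than
$2$ when there are arbitrarily short closed geodesics.
Double points are known to be non-conical (see \cite{JKLO,LM}), but this
gives no bound, since the non-conical limit set has dimension $2$ \cite{MjY}.

In this paper we settle the problem for all Kleinian surface groups, and we
obtain a bound which depends only on $S$ (Theorem \ref{B2}).
The uniformity appears to be new even for the fibre groups of closed
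hyperbolic $3$-manifolds.
The main step is to show that every double point is the endpoint of a
geodesic ray which spends a uniformly bounded total time near any point of
the thick part of $\HH^3/\Gamma$ (Proposition \ref{E1}).

\section{Double points}\label{SB}

Let $S$ be an orientable surface of finite type with $\chi(S)<0$.
A \emph{Kleinian surface group} is the image, $\Gamma$, of a discrete
faithful representation $\pi_1(S)\to\PSL_2(\CC)$ under which peripheral
elements are parabolic. Other elements may be parabolic too.
We identify $\Gamma$ with $\pi_1(S)$, and write $N=\HH^3/\Gamma$.

Let $\Teich(S)$ be the Teichm\"uller space of complete finite-area
hyperbolic structures on $S$.
For $X\in\Teich(S)$, the group $\Gamma$ acts on the universal cover
$\tilde X\cong\HH^2$. The ideal boundaries of the various $\tilde X$ are
canonically identified with a single circle, $S^1$.

Each geometrically infinite end of $N$ (relative to the cusps) has an
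ending lamination, which we regard as a geodesic lamination on $S$.
We need just one property of it, due to Thurston and Bonahon \cite{Bon}.
It is contained in the Hausdorff limit of a sequence of distinct simple
closed geodesics of $S$, which are represented in $N$ by closed geodesics
of bounded length.

The next theorem is due to Mj \cite{Mj1,Mj2,Mj3}.
(If there are accidental parabolics, one composes the map of \cite{Mj3}
with the map of \cite{F} onto the limit set of a geometrically finite group
having the same parabolics.)

\begin{thm}\label{B1}
There is a continuous equivariant surjection $f:S^1\to\Lambda$.
If $\xi\in\Lambda$ has more than one preimage, then either $\xi$ is a
parabolic fixed point, or there is a lift of a leaf of an ending lamination
both of whose endpoints are sent to $\xi$.
\end{thm}

By equivariance, $f$ sends the fixed points in $S^1$ of a non-trivial
element onto its fixed points in $\partial\HH^3$.
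We call a point with more than one preimage a \emph{double point}.

Recall that the packing dimension of a countable union of sets of upper box
dimension at most $s$ is at most $s$, and that packing dimension is an upper
bound for Hausdorff dimension. Our main result is as follows.

\begin{thm}\label{B2}
There is some $\delta>0$, depending only on the topological type of $S$,
such that for every Kleinian surface group $\Gamma\cong\pi_1(S)$,
the set of double points of $f$ has packing dimension, and hence Hausdorff
dimension, at most $2-\delta$.
\end{thm}

For example, one bound less than $2$ serves for the Cannon--Thurston curves
of all hyperbolic $3$-manifolds which fibre over the circle with fibre $S$.
The theorem also has a consequence for arbitrary finitely generated groups.

\begin{cor}\label{B3}
Let $G$ be a finitely generated Kleinian group with connected limit set.
Then the set of cut points of the limit set has packing dimension less than
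$2$. If $G$ is torsion-free, this dimension is at most $2-\delta'$, where
$\delta'>0$ depends only on the number of generators of $G$.
\end{cor}

The constant produced by our argument is very small, and we do not know
whether it can be chosen independently of $S$.

\section{The thick part}\label{SC}

From now on, $\Gamma$ is a Kleinian surface group.
We assume that it is not Fuchsian, since otherwise $f$ is injective.
Let $H\subseteq\HH^3$ be the convex hull of $\Lambda$, and let $C=H/\Gamma$.
A constant is \emph{uniform} if it depends only on $S$.
We refer to \cite{Ma} for standard facts about Kleinian groups.
In particular, $\partial C$, with its path metric, is a possibly empty union
of $\pi_1$-injective complete hyperbolic surfaces of total area at most
$4\pi|\chi(S)|$.

Consider the set of points of $\HH^3$ moved at most $\mu$ by some
non-trivial element of $\Gamma$.
We fix a universal $\mu>0$ so small that the components of this set are
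horoballs or tubes about axes, at distance at least $5$ from each other.
A \emph{thin region} is a component which is either a horoball or a tube of
radius at least $3$. Its stabiliser is a maximal cyclic subgroup of $\Gamma$.
A point of $\HH^3$ is \emph{thick} if it is not in the interior of a thin
region. The \emph{depth} of a point is its distance from the set of thick
points. For each $D\ge0$ there is some $\mu(D)>0$ with the following
property:
\begin{equation}\label{margulis}
\parbox{0.82\textwidth}{if $\gamma\ne1$ moves $y$ less than $\mu(D)$, then
$y$ has depth greater than $D$, and lies in a thin region preserved by
$\gamma$.}
\end{equation}

If $\gamma$ has complex length $t+i\phi$, and $y$ is at distance $r$ from
its axis, then
\begin{equation}\label{displ}
\sinh^2\frac{d(y,\gamma y)}2
=\cosh^2 r\,\sinh^2\frac t2+\sinh^2 r\,\sin^2\frac\phi2 .
\end{equation}
Thus, moving $y$ a distance $s$ directly away from the axis multiplies
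$\sinh(d(y,\gamma y)/2)$ by at least $\cosh s$.
The same formula shows that two points of the boundary of a tube, at
distance $d$ in $\HH^3$, are joined in that boundary by a path of length at
most $\pi\sinh(d/2)$.
Both statements also hold for parabolics and horoballs.

We will use the Volume Growth Theorem of Brock, Canary and Minsky
\cite[Section 1.1]{BrCM}. (Another proof is given in \cite{Bow2}.)
It involves a uniform constant $\epsilon_1$, smaller than a Margulis
constant $\epsilon_0$.

\begin{thm}\label{C1}
Let $x$ lie in the $\epsilon_1$-thick part of $C$, and let $r\ge1$.
The set of points joined to $x$ by a path of length at most $r$ in the
$\epsilon_1$-thick part of $C$ has volume at most $c_1r^{|\chi(S)|}$,
where $c_1$ is uniform.
\end{thm}

We first put this in a discrete form.
Choose a maximal $1$-separated subset of the image in $C$ of the thick
points of $H$, and let $V\subseteq H$ be its preimage.
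Every thick point of $H$ is within distance $1$ of $V$.
Given $K\ge5$ and thick points $x,y\in H$, let $\rho(x,y)$ be the least $n$
for which there are thick points $x=x_0,\dots,x_n=y$ of $H$ with
$d(x_{i-1},x_i)\le K$ for all $i$.
This is a $\Gamma$-invariant metric, which may take the value $\infty$.

\begin{lem}\label{C2}
For any thick point $x\in H$, the number of orbits $\Gamma v\subseteq V$
with $\rho(x,\Gamma v)\le n$ is at most $c_2(n+1)^{|\chi(S)|}$, where $c_2$
depends only on $S$ and $K$.
\end{lem}

\begin{proof}
In this proof, bounds may depend on $S$ and $K$.
Form a graph with vertex set $V/\Gamma$ by joining vertices at distance at
most $K+2$ in $N$. It has bounded valence, and it is enough to bound the
size of its balls of radius $n$.

Let $R$ be a large constant, and call a vertex \emph{exceptional} if it is
within $R$ of $\partial C$.
By \eqref{margulis}, such a vertex is within $R$ of a point at which the
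injectivity radius of $N$, and hence of $\partial C$, is bounded below.
Since $\partial C$ has bounded area, there are boundedly many exceptional
vertices.

Let $v$ be any other vertex. If $v$ lies in the $\epsilon_0$-thin part of
$N$, move it radially to the boundary of that part; otherwise leave it
where it is. Call the result $v^*$.
By \eqref{margulis} and \eqref{displ}, $d(v,v^*)$ is bounded.
A ball of definite radius about $v^*$ is embedded and lies in the
$\epsilon_1$-thick part, and these balls have bounded overlap.
If $v$ and $w$ are adjacent, then $v^*$ and $w^*$ are joined by a path of
bounded length in the $\epsilon_1$-thick part: take a shortest geodesic and
replace each passage through a tube or cusp by a path in its boundary.
If $R$ is large enough, all these balls and paths lie in $C$.
Theorem \ref{C1} now gives the required estimate for balls in the subgraph
spanned by the non-exceptional vertices.

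Finally, the part of any path which follows its last exceptional vertex lies
in this subgraph, and starts at one of boundedly many vertices.
The estimate for the whole graph follows.
\end{proof}

Given $X\in\Teich(S)$, we say that $z\in\tilde X$ is \emph{$\eta$-thick}
if every non-trivial element of $\Gamma$ moves it at least $\eta$.

\begin{lem}\label{C3}
Given $\eta>0$ and $0<\theta\le1$, there is some $L=L(\eta,\theta,S)$ with
the following property. If $z\in\tilde X$ is $\eta$-thick, then the fixed
points of the non-trivial elements moving $z$ at most $L$ cut $S^1$ into
arcs subtending angles less than $\theta$ at $z$.
In particular, two of these elements do not commute.
\end{lem}

\begin{proof}
Use the disc model with $z=0$. By the area bound, any point $w$ is moved at
most a uniform distance $D$ by some $u\ne1$.
Let $p,q$ be the fixed points of $u$, with $p=q$ if $u$ is parabolic.
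Writing $u(w)=(aw+b)/(\bar bw+\bar a)$ with $|a|^2-|b|^2=1$, we have
\[
\sinh\frac{d(w,uw)}2=\frac{|b|\,|w-p|\,|w-q|}{1-|w|^2},
\qquad |b|=\sinh\frac{d(0,u0)}2\ge\sinh\frac\eta2 .
\]
So $|w-p|\,|w-q|\le(1-|w|^2)\sinh(D/2)/\sinh(\eta/2)$.
Now let $w$ range over a circle about $0$ which is sufficiently close to the
boundary, and note that $u$ moves $0$ at most $D+2d(0,w)$.
\end{proof}

\begin{lem}\label{C4}
Given $D\ge0$, there is some $L_1=L_1(D,S)$ with the following property.
If $y\in H$ has depth at most $D$, then there is a loxodromic $g\in\Gamma$,
with translation length in $[4,L_1]$, whose axis passes within $L_1$ of $y$
and contains a point at distance at least $2$ from every thin region.
\end{lem}

\begin{proof}
We first find two non-commuting elements which move $y$ a bounded distance.
Let $R$ be a large constant. If $y$ is within $R$ of $\partial H$, use
\eqref{margulis} and apply Lemma \ref{C3} to a component of $\partial C$.
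Suppose then that the ball $B(y,R)$ lies in $H$.
By Theorem \ref{C1}, there is a uniform $r_0$ such that $C$ contains no
embedded ball of radius $r_0$.
So each point of $B(y,R-r_0)$ is moved at most $2r_0$ by a non-trivial
element. Let $u$ be such an element for $y$, and move $y$ a distance $R-r_0$
directly away from the axis or fixed point of $u$, to a point $y'$.
If $R$ is large in terms of $D$ and $r_0$, then by \eqref{margulis} and
\eqref{displ}, every non-trivial element commuting with $u$ moves $y'$ more
than $2r_0$. Thus the element associated to $y'$ does not commute with $u$.

The two elements freely generate a free group.
Now the discrete faithful representations of the free group of rank $2$
whose generators move a given point at most a given distance form a compact
set. For each such representation, there are two loxodromic words whose axes
are distinct and less than $1$ apart, because the pairs of fixed points of
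loxodromics are dense among pairs of limit points.
These conditions are open.
By compactness, we find two such loxodromics in $\Gamma$ with bounded
translation lengths, and with axes at bounded distance from $y$.

At least one of the two axes is not the axis of a thin region.
It therefore does not lie in the open $2$-neighbourhood of any one thin
region. These neighbourhoods are disjoint, so the axis contains a point
outside all of them. Take $g$ to be a suitable power of the corresponding
element.
\end{proof}

\section{Centres of ideal triangles}\label{SD}

Let $X\in\Teich(S)$. We say that a map $F:\tilde X\to H$ is
\emph{admissible} if it is equivariant and has Lipschitz constant less than
$2$. By a \emph{triple} we mean an ordered triple of distinct points of
$S^1$. A triple $\tau$ spans an ideal triangle in $\tilde X$, whose centre
we denote by $c_X(\tau)$. It is at distance less than $1$ from each side.
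Write
\[
Y(\tau)=\{F(c_X(\tau))\mid X\in\Teich(S),\
F:\tilde X\to H \text{ admissible}\}\subseteq H .
\]
The aim of this section is to show that $Y(\tau)$ projects to $N$ with
coarsely bounded multiplicity.

\begin{prop}\label{D1}
There are uniform constants $k$ and $L_2$ such that, for every triple
$\tau$, the set $Y(\tau)$ is covered by a family consisting of at most one
thin region from each $\Gamma$-orbit, together with the closed balls of
radius $L_2$ about at most $k$ points from each $\Gamma$-orbit in $V$.
\end{prop}

Fix $\eta>0$ with $2\eta\le\mu(0)$ and $\sinh(\eta/2)<1/e$.
We divide the points $F(c_X(\tau))$ into two kinds, according to whether or
not $c_X(\tau)$ is $\eta$-thick.

\begin{lem}\label{D2}
The points $F(c_X(\tau))$ for which $c_X(\tau)$ is not $\eta$-thick are
covered by thin regions, no two of which are in the same $\Gamma$-orbit.
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ be primitive and represent a simple closed curve,
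possibly peripheral. If $t\ge0$ is its translation length on $\tilde X$,
then its standard open collar is the convex set
\[
\{w\in\tilde X\mid \sinh(d(w,\gamma w)/2)<\cosh(t/2)\}.
\]
By the collar lemma, this is disjoint from its translates by elements
outside $\langle\gamma\rangle$.

We claim that whether or not a geodesic line $\sigma$ meets the collar
depends only on its endpoints in $S^1$, and not on $X$.
If $\sigma$ separates the fixed points of $\gamma$, or ends at one of them,
then it meets the collar. Otherwise, it meets the collar if and only if it
crosses $\gamma\sigma$.
Indeed, if $t>0$ and $\sigma$ is at distance $r$ from the axis, then its
projection to the axis has length $2\operatorname{arcsinh}(1/\sinh r)$, and
so both conditions say that $\sinh r\,\sinh(t/2)<1$.
If $\gamma$ is the map $w\mapsto w+1$ of the upper half-plane, then both say
that $\sigma$ is a semicircle of radius greater than $1/2$.
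This proves the claim.

Now suppose that $z=c_X(\tau)$ is moved less than $\eta$ by some
$\gamma\ne1$, which we can take to be primitive.
Then $\gamma$ represents a simple closed curve.
By \eqref{margulis}, $F(z)$ lies in a thin region with stabiliser
$\langle\gamma\rangle$.
By the choice of $\eta$, the collar of $\gamma$ contains $B(z,1)$, and so it
meets all three sides of the triangle spanned by $\tau$.
By the claim, it does so in every hyperbolic structure.

If two thin regions in one orbit arose in this way, then in any one
structure we would have two disjoint open convex sets, each meeting all
three sides. A geodesic separating these sets would cross all three sides of
an ideal triangle, which is impossible.
\end{proof}

\begin{lem}\label{D3}
There are uniform constants $k$ and $L_2$ such that the points
$F(c_X(\tau))$ for which $c_X(\tau)$ is $\eta$-thick are covered by balls of
radius $L_2$ about at most $k$ points from each $\Gamma$-orbit in $V$.
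\end{lem}

\begin{proof}
Choose $\theta\le1$ so that moving each vertex of an ideal triangle through
an angle less than $\theta$, as seen from the centre, moves the centre less
than $\eta$. Let $L=L(\eta,\theta,S)$ be given by Lemma \ref{C3}, and set
$L_2=2L+1$.

Suppose that $z=c_X(\tau)$ is $\eta$-thick.
Then two non-commuting elements move $F(z)$ at most $2L$.
If $F(z)$ lies in a thin region, then one of them, $u$, moves this region
off itself, and so $[F(z),uF(z)]\subseteq H$ contains a thick point.
In any case, $F(z)$ is within $L_2$ of some $v\in V$.
Call the points $v$ which arise in this way, for some $X$ and $F$,
\emph{active}. We must bound the number of active points in an orbit.

For $v\in V$, let $P(v)\subseteq S^1$ be the set of fixed points of the
non-trivial elements which move $v$ at most $2L+2L_2$.
Since $v$ is thick, $|P(v)|$ is uniformly bounded.
Also $P(\gamma v)=\gamma P(v)$.
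Partition $S^1$ into the points of $P(v)$ and the complementary open arcs,
and call a product of three of these pieces a \emph{$v$-box}.
The number of $v$-boxes is at most a uniform constant $k$.

Suppose that $v$ is active, with $X$, $F$ and $z$ as above.
Then $P(v)$ contains the fixed points of the non-trivial elements moving $z$
at most $L$, so each piece subtends an angle less than $\theta$ at $z$.
If $\gamma\tau$ lies in the same $v$-box as $\tau$, then
$d(\gamma z,z)=d(c_X(\gamma\tau),c_X(\tau))<\eta$, and so $\gamma=1$.
Thus the $v$-box containing $\tau$ contains no other point of $\Gamma\tau$.
Note that this conclusion does not mention $X$ or $F$.

Now fix any $v\in V$. If $\gamma v$ is active, then the $v$-box containing
$\gamma^{-1}\tau$ contains no other point of $\Gamma\tau$.
Since $\Gamma$ acts freely on triples, there are at most $k$ such $\gamma$.
\end{proof}

Proposition \ref{D1} is the combination of Lemmas \ref{D2} and \ref{D3}.

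\section{Transient geodesics}\label{SE}

We say that a geodesic segment or ray $\sigma\subseteq H$ is
\emph{$M$-transient} if, for every $a\in\HH^3$, the points of $\sigma$ which
lie outside all thin regions and at distance less than $2$ from $\Gamma a$
have total length at most $M$.
The condition bounds the time spent in certain open sets, so by Fatou's
lemma it passes to limits of geodesics.

\begin{prop}\label{E1}
There is a uniform $M$ such that every double point is the endpoint of an
$M$-transient ray.
\end{prop}

The ray will be a limit of segments with endpoints in sets $Y(\tau)$.
To connect such endpoints inside $Y(\tau)$, we use the following version of
Thurston's interpolation of pleated surfaces.
Its proof is postponed to the end of Section \ref{SF}.

\begin{lem}\label{E2}
There is a connected set $\DD\subseteq\Teich(S)$ such that:

{\rm (1)} every $X\in\DD$ has an admissible map;

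{\rm (2)} if a simple closed curve of $S$ is represented in $N$ by a closed
geodesic of length $t$, then it has length at most $t+1$ in some $X\in\DD$.
\end{lem}

From now on, we define $\rho$ using the uniform constant
$K=\max\{5,2L_2\}$.
A \emph{chain} is a sequence $y_0,\dots,y_n$ of thick points of $H$ such
that consecutive points are either at most $K$ apart, or lie on the boundary
of the same thin region. Thin regions are strictly convex, so in either case
any thick point of $[y_{i-1},y_i]$ is within $K$ of an endpoint.

The next lemma is a version, for our setting, of Gerasimov's lower bound on
Floyd distances in relatively hyperbolic groups \cite{G}.
We prove it by a bisection argument, as in Frink's metrisation lemma.

\begin{lem}\label{E3}
If $y_0,\dots,y_n$ is a chain and $p$ is a thick point of $[y_0,y_n]$, then
\[
\sum_{i=0}^n2^{-\rho(p,y_i)}\ge\frac14 .
\]
\end{lem}

\begin{proof}
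We use induction on $n$, the case $n=0$ being trivial.
Let $W$ be the sum. Choose $j$ so that the sums over $i<j$ and over $i>j$
are both at most $W/2$.
Triangles in $\HH^3$ are $1$-thin, so $p$ is within $2$ of a point $q$ on
one of the segments
\[
[y_0,y_{j-1}],\quad[y_{j-1},y_j],\quad[y_j,y_{j+1}],\quad[y_{j+1},y_n],
\]
where we omit those involving an index outside $\{0,\dots,n\}$.

This segment contains a thick point $p'$ within $3$ of $q$.
To see this, suppose that $q$ lies in the interior of a thin region.
If the region is a tube, let $u$ be $\sinh$ of the distance to its axis.
If it is a horoball, place its centre at $\infty$ and let $u$ be the
reciprocal of height. Along any geodesic we have $u''\ge u$ where $u>0$.
So in one of the two directions along the segment, $u$ is multiplied by at
least $\cosh s$ over a distance $s$.
Since $q$ has depth at most $2$, and tubes have radius at least $3$, the
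value of $u$ on the boundary of the region is at most
$u(q)\sinh3/\sinh1<u(q)\cosh3$.
The endpoints of the segment are thick, so the segment reaches this boundary
within distance $3$ of $q$.

Thus $\rho(p,p')\le1$. If the segment is one of the middle two, then
$\rho(p,y_i)\le2$ for one of its endpoints $y_i$, and so $W\ge1/4$.
If it is $[y_0,y_{j-1}]$, then by induction
\[
\frac14\le\sum_{i<j}2^{-\rho(p',y_i)}\le2\sum_{i<j}2^{-\rho(p,y_i)}\le W .
\]
The remaining case is symmetric.
\end{proof}

\begin{lem}\label{E4}
There is a uniform $M$ with the following property.
Let $\tau$ be a triple, and let $F,F'$ be admissible maps for
$X,X'\in\DD$. Then the segment from $w=F(c_X(\tau))$ to
$w'=F'(c_{X'}(\tau))$ is $M$-transient.
\end{lem}

\begin{proof}
{\bf Step 1.} We show that $w$ and $w'$ lie in a connected subset of
$Y(\tau)$.
For $Z\in\DD$, let $Y_Z$ be the set of images of $c_Z(\tau)$ under admissible
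maps. It is non-empty. It is also convex, since the geodesic homotopy
between two admissible maps consists of admissible maps.
As $Z'\to Z$, there are equivariant homeomorphisms $\tilde Z'\to\tilde Z$
with bilipschitz constants tending to $1$. They extend by the identity on
$S^1$, so the images of $c_{Z'}(\tau)$ tend to $c_Z(\tau)$.
Composing with these, we see that $d(y,Y_{Z'})\to0$ for each $y\in Y_Z$.
A partition of $Y=\bigcup_{Z\in\DD}Y_Z$ into two relatively open sets
therefore induces such a partition of $\DD$. Hence $Y$ is connected.

{\bf Step 2.} We construct a chain.
We can assume that $[w,w']$ contains at least two thick points.
Let $y$ and $y'$ be the first and the last.
Take the family given by Proposition \ref{D1}.
Add to it the balls of radius $L_2$ about $y$ and $y'$, and the thin regions
containing $[w,y]$ and $[y',w']$ if these segments are non-degenerate.
We get a locally finite closed cover of the connected set
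$[y,w]\cup Y\cup[w',y']$.
So there is a finite sequence of distinct members of the family, running
from the ball about $y$ to the ball about $y'$, in which consecutive members
meet. No two thin regions are consecutive.

Replace each ball by its centre. Replace each thin region by its two points
nearest to the centres of the adjacent balls. These points are thick, and
they lie in $H$ by convexity.
This gives a chain $y=y_0,\dots,y_n=y'$.
Each $y_i$ is within $L_2$ of the centre of a ball in the sequence, and each
ball accounts for at most three of the $y_i$.
Apart from $y$ and $y'$, the centres lie in $V$, with at most $k$ in each
orbit. By Lemma \ref{C2}, there is therefore a uniform $c_3$ such that
\begin{equation}\label{summable}
\sum_{i=0}^n2^{-\rho(x,\Gamma y_i)/2}\le c_3
\qquad\text{for every thick } x\in H .
\end{equation}

{\bf Step 3.} Let $a\in\HH^3$, and let $A$ be the set of thick points of
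$[w,w']$ at distance less than $2$ from $\Gamma a$.
Thus $A\subseteq[y_0,y_n]$. Suppose that $A$ contains a point $x$.
For any $p\in A$ we have $\rho(p,\Gamma x)\le1$, and so
\[
\rho(p,y_i)\ge\rho(x,\Gamma y_i)-1,
\qquad\text{as well as}\qquad
\rho(p,y_i)\ge d(p,y_i)/K .
\]
Average these two inequalities, substitute in Lemma \ref{E3}, and integrate
over $A$. This gives
\[
\frac{\operatorname{length}(A)}4\le
\sum_{i=0}^n2^{(1-\rho(x,\Gamma y_i))/2}\int_A2^{-d(p,y_i)/(2K)}\,dp .
\]
Since $A$ lies in a geodesic, each integral is at most $4K/\log2$.
By \eqref{summable}, the length of $A$ is uniformly bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{E1}]
Let $\xi$ be a double point. If it is a parabolic fixed point, take a ray in
$H$ which lies in the corresponding thin region.
Otherwise, by Theorem \ref{B1}, we have $\xi=f(l^-)=f(l^+)$, where $l^\pm$
are the endpoints of a lifted leaf of an ending lamination.
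By the property of ending laminations recalled in Section \ref{SB}, there
are distinct loxodromics $\alpha_n\in\Gamma$, representing simple closed
curves and having bounded translation lengths in $\HH^3$, whose fixed points
$\alpha_n^\pm\in S^1$ tend to $l^\pm$.

Fix $q\in S^1\setminus\{l^-,l^+\}$, and for large $n$ set
$\tau_n=(\alpha_n^-,\alpha_n^+,q)$.
Fix $X_0\in\DD$. By Lemma \ref{E2}, there are $X_n\in\DD$ in which the
lengths of the $\alpha_n$ are bounded.
Choose admissible maps $F_0$ and $F_n$, and set
\[
w_n=F_0(c_{X_0}(\tau_n)),\qquad w_n'=F_n(c_{X_n}(\tau_n)).
\]
By Lemma \ref{E4}, the segments $[w_n,w_n']$ are $M$-transient.
The triples $\tau_n$ converge, so $w_n$ tends to some $w\in H$.

It remains to show that $w_n'\to\xi$.
The point $c_{X_n}(\tau_n)$ is within $1$ of the axis of $\alpha_n$ in
$\tilde X_n$, so $d(w_n',\alpha_nw_n')$ is bounded.
Both fixed points $f(\alpha_n^\pm)$ tend to $\xi$.
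By the convergence property of discrete groups, the maps $\alpha_n$
therefore tend to the constant $\xi$, locally uniformly on
$(\HH^3\cup\partial\HH^3)\setminus\{\xi\}$.
If a subsequence of $(w_n')$ had a limit other than $\xi$, then along it we
would have $\alpha_nw_n'\to\xi$, and so $d(w_n',\alpha_nw_n')\to\infty$,
a contradiction. Thus the segments converge to the ray $[w,\xi)$, which is
therefore $M$-transient.
\end{proof}

\section{Dimension}\label{SF}

Let $M$ be the uniform constant of Proposition \ref{E1}.

\begin{prop}\label{F1}
There is a uniform $\delta>0$ such that the set of endpoints of
$M$-transient rays has packing dimension at most $2-\delta$.
\end{prop}

At scales corresponding to the thick part, we find holes of definite size,
as in the usual porosity arguments (cf.\ \cite{Tu,KR}).
The other scales are handled by weighting with an exponential of the depth,
in the manner of Eskin and Margulis \cite{EM}.

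We use the upper half-space model $\CC\times(0,\infty)$, chosen so that no
non-trivial element of $\Gamma$ fixes $\infty$.
Let $Q_0\subseteq\CC$ be a closed square of side $h_0$.
Let $E$ be the set of $\xi\in Q_0$ for which the vertical ray
$\{\xi\}\times(0,h_0]$ lies in the $\frac12$-neighbourhood of an
$M$-transient ray.
Rays with the same endpoint are asymptotic, so countably many sets of this
form cover the endpoints in $\CC$ of all $M$-transient rays.
It is therefore enough to bound the upper box dimension of $E$.

Fix an integer $b$ with $\log b\ge13$, and set $\beta=\log b+1$.
Subdivide $Q_0$ into $b^2$ equal closed squares, its \emph{children}, and
repeat. For a square $Q$ obtained in this way, with centre $z$ and side
$h=h(Q)$, set $y_Q=(z,h)$, and let $\dep(Q)$ be the depth of $y_Q$.
If $Q'$ is a child of $Q$, then $d(y_Q,y_{Q'})\le\beta$, so their depths
differ by at most $\beta$.
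We say that $Q$ is \emph{deep} if $\dep(Q)>\beta$, and \emph{shallow}
otherwise.

\begin{lem}\label{F2}
If $Q$ is deep, then the average of $\dep(Q')-\dep(Q)$ over the children
$Q'$ of $Q$ is at most $-1$.
\end{lem}

\begin{proof}
The points $y_Q$ and $y_{Q'}$ all lie in one thin region.
Let $p,q\in\CC$ be the endpoints of its axis, or let $p=q$ be its centre if
it is a horoball. Set
\[
\varphi(z,h)=\frac{\sqrt{(|z-p|^2+h^2)(|z-q|^2+h^2)}}{h}.
\]
For a tube, $\varphi/|p-q|$ is $\cosh$ of the distance to the axis.
For a horoball, $\log\varphi$ is a Busemann function.
In both cases, the sum of the depth and $\log\varphi$ varies by at most
$\log2$ over the region.

Let $y_Q=(z,h)$, and suppose that the centre $z'$ of $Q'$ is at least $h/10$
from both $p$ and $q$. Then $|z-p|^2+h^2\le221\,|z'-p|^2$, and likewise for
$q$. So $\varphi(y_{Q'})\ge b\,\varphi(y_Q)/221$, which gives
$\dep(Q')-\dep(Q)\le7-\log b$.
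There are at most $2(b/5+1)^2\le b^2/4$ other children.
The average is thus at most $\frac34(7-\log b)+\frac14(\log b+1)\le-1$.
\end{proof}

\begin{lem}\label{F3}
There is a uniform $m\ge1$ such that every shallow square $Q$ has a
descendant, $m$ generations below it, which is disjoint from $E$.
\end{lem}

\begin{proof}
Pass to a child of $Q$ which does not touch $\partial Q$, and then pass
repeatedly to a child of least depth.
By Lemma \ref{F2}, all these squares have depth at most $2\beta$.
They are at distance at least $h(Q)/b$ from $\partial Q$.
Let $Q_1$ be the one $j$ generations below $Q$, where $j$ is a large uniform
constant. We can assume that $Q_1$ meets $E$.
Then $y_{Q_1}$ is within $2$ of a point of $H$.
Apply Lemma \ref{C4} to that point, with $D=2\beta+2$.
We get a loxodromic $g$, whose axis contains a point $(z_1,h_1)$ within
$L_1+2$ of $y_{Q_1}$, and a point $a$ at distance at least $2$ from every
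thin region.

The open balls $B(g^ia,2)$ are disjoint from each other and from the thin
regions. Suppose that an $M$-transient ray contains a segment of length $T$
lying within $1$ of the axis.
Then it passes within $1$ of at least $(T-2)/L_1-1$ of the points $g^ia$,
and it spends time at least $1$ in each of the corresponding balls.
So $T\le T_0$, where $T_0=(M+1)L_1+2$.

The axis is a semicircle of radius at least $h_1$.
Follow it downwards from $(z_1,h_1)$ to an endpoint $p$.
At height $t\le h_1$, its horizontal distance from $p$ is at most $t^2/h_1$.
Let $\kappa=e^{-T_0-2}/16$, and let $\Delta$ be the disc of radius
$\kappa h_1$ about $p$.
Now $h_1$ is uniformly comparable to $h(Q_1)$, and $\Delta$ lies within a
uniform multiple of $h(Q_1)$ of $Q_1$.
So we can choose $j$ such that $h_1\le h_0$ and $\Delta\subseteq Q$.

If $\xi\in\Delta$ and $4\kappa h_1\le t\le h_1/4$, then the distance from
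$(\xi,t)$ to the axis is at most $t/h_1+\kappa h_1/t\le1/2$.
These points form a vertical segment of length $T_0+2$.
If $\xi$ were in $E$, then some $M$-transient ray would contain two points
within $1$ of the axis and at least $T_0+1$ apart.
By convexity, the segment between them would lie within $1$ of the axis,
contradicting the bound above.
Thus $\Delta\cap E=\emptyset$.
The radius of $\Delta$ is at least a uniform multiple of $h(Q)$, so $\Delta$
contains a descendant of $Q$ from a uniformly bounded generation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{F1}]
Let $0<s\le1/\beta$ and $0<\delta<1$, and give each square the weight
\[
\omega(Q)=h(Q)^{2-\delta}e^{s\dep(Q)} .
\]
Define the \emph{successors} of a deep square to be its children, and those
of a shallow square to be its descendants, $m$ generations below, which meet
$E$. The successors of $Q$ cover $E\cap Q$.
We use Lemmas \ref{F2} and \ref{F3}, together with the inequality
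$e^x\le1+x+x^2$ for $|x|\le1$.
They show that the total weight of the successors, divided by $\omega(Q)$,
is at most
\[
b^{\delta}(1-s+s^2\beta^2)
\qquad\text{or}\qquad
b^{m\delta}e^{sm\beta}(1-b^{-2m}),
\]
according as $Q$ is deep or shallow.
Choosing first $s$ and then $\delta$ small enough, we make both quantities
at most $1$. These choices are uniform.

Given $n$, start with $Q_0$, and keep replacing squares of generation less
than $n$ by their successors.
We arrive at a cover of $E$ by squares of generations between $n$ and $n+m$,
of total weight at most $\omega(Q_0)$.
Each has weight at least $(h_0b^{-n-m})^{2-\delta}$.
So $E$ is covered by $O(b^{n(2-\delta)})$ squares of side at most
$h_0b^{-n}$, and its upper box dimension is at most $2-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B2}]
Combine Propositions \ref{E1} and \ref{F1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B3}]
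We can assume that $G$ is non-elementary.
Passing to a subgroup of finite index, which does not change the limit set
$\Lambda_G$, we can also assume that $G$ is torsion-free, with $r$ generators
say. Each component $\Omega$ of $\partial\HH^3\setminus\Lambda_G$ is simply
connected. By Ahlfors's finiteness theorem, its stabiliser is a Kleinian
surface group with limit set $\partial\Omega$.
By Bers's area inequality, the surface has $|\chi|\le2r-2$.
Let $f_\Omega:S^1\to\partial\Omega$ be its Cannon--Thurston map.
There are countably many components, so by Theorem \ref{B2} it is enough to
show that every cut point $\xi$ of $\Lambda_G$ is a double point of some
$f_\Omega$.

Suppose not. Write $\Lambda_G\setminus\{\xi\}=A\sqcup B$, with $A$ and $B$
non-empty and relatively open.
Each set $\partial\Omega\setminus\{\xi\}$ is a continuous image of a circle
or an open arc, and so lies in $A$ or in $B$.
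Adjoin $\Omega$ to $A$ or to $B$ accordingly.
This partitions $\partial\HH^3\setminus\{\xi\}$ into two non-empty sets.
Both are open. For, a point of $A$ is the centre of an open disc missing
$B\cup\{\xi\}$, and any $\Omega$ which meets this disc has a boundary point
in it, and so is adjoined to $A$; the same applies to $B$.
This contradicts the connectedness of a punctured sphere.
\end{proof}

\begin{proof}[Proof of Lemma \ref{E2}]
It is enough to construct maps into $\HH^3$, since we can compose them with
the nearest point retraction to $H$.

Suppose first that $S$ is closed.
Tholozan \cite[Corollary 3]{Th} showed that, for any representation of
$\pi_1(S)$ into the isometry group of $\HH^3$ and any $a>1$, the set of
$X\in\Teich(S)$ having an equivariant map $\tilde X\to\HH^3$ with Lipschitz
constant less than $a$ is homeomorphic to $\Teich(S)$.
Let $\DD$ be this set for $a=2$.
For (2), take a pleated surface realising the curve.

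Now suppose that $S$ has punctures. We use Penner's coordinates \cite{P}.
Choose, equivariantly, a horoball in $\HH^3$ at the fixed point of each
maximal peripheral subgroup. These fixed points are distinct.
So each essential arc $e$ joining punctures is realised by a geodesic, and
has a lambda length $\lambda(e)=\exp(d/2)$, where $d$ is the signed distance
between the horoballs at its ends.
For an ideal triangulation $T$, let $X_T\in\Teich(S)$ underlie the decorated
structure in which the edges of $T$ have these lambda lengths.
Mapping each triangle isometrically gives an equivariant $1$-Lipschitz map
$\tilde X_T\to\HH^3$.

Suppose that $T'$ is obtained from $T$ by flipping the diagonal $e$ of a
quadrilateral with consecutive sides $e_1,\dots,e_4$ to the other diagonal
$e'$. Set $P=\lambda(e_1)\lambda(e_3)+\lambda(e_2)\lambda(e_4)$.
In $\HH^3$ we have Ptolemy's inequality $\lambda(e)\lambda(e')\le P$, while
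in $\HH^2$ the corresponding relation is an equality.
Increase the coordinate of $e$ from $\lambda(e)$ to $P/\lambda(e')$, keeping
the others fixed. This gives a path from $X_T$ to $X_{T'}$, along which the
lambda lengths of both diagonals are at least their values in $\HH^3$.

At any point of this path, map the edges of $T$ other than $e$, and the
triangles outside the quadrilateral, isometrically as before.
In the hyperboloid model, a point on a side of the quadrilateral is a
positive combination of the null vectors representing the horocycles at its
ends. Its image is the same combination of the corresponding null vectors
for $\HH^3$. For two such points, $\cosh$ of their distance is a combination
of squares of lambda lengths with non-negative coefficients.
So the map on the boundary of the quadrilateral does not increase distances.
By Valentine's theorem \cite{V}, any $1$-Lipschitz map from a subset of
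$\HH^3$ to $\HH^3$ has a $1$-Lipschitz extension.
We use this to extend over one lift of the quadrilateral, and then extend
equivariantly. Thus (1) holds along the path.
Let $\DD$ be the union of all these paths.
It is connected, since any two ideal triangulations are related by flips
\cite{Ha}.

To prove (2), let $\alpha\in\Gamma$ represent the curve, and let $T_n$ be the
image of a fixed triangulation under the $n$th power of the Dehn twist about
it. The lifted edges of $T_n$ which cross the axis of $\alpha$ form a
sequence $(l_i)_i$, in which consecutive edges bound a triangle, and
$l_{i+j}=\alpha l_i$ for some $j$ independent of $n$.
With a suitable indexing, $l_0,\dots,l_j$ all converge to the axis as
$n\to\infty$. By the continuity of $f$, their realisations converge to the
axis of $\alpha$ in $\HH^3$.
Fix a point on the latter axis, and let $y_i$ be the nearest point to it on
the realisation of $l_i$.
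The piecewise geodesic path through $y_0,y_1,\dots,y_j,\alpha y_0$ is the
image of a path of the same length in $\tilde X_{T_n}$, joining a point to
its translate by $\alpha$. This length tends to $t$.
So the curve has length at most $t+1$ in $X_{T_n}$ for large $n$.
\end{proof}

\end{document}
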